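\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{R{\mathcal H}om}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Kum}{\operatorname{Kum}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Img}{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
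\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Hyper-K\"ahler manifolds swept out by elliptic curves]{Very general polarized hyper-K\"ahler manifolds swept out by elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Voisin asked whether a projective hyper-K\"ahler manifold which is very general in moduli can be swept out by elliptic curves. We show that this happens in every dimension $2n\geq 6$. We produce a component of the moduli space of polarized manifolds of generalized Kummer type all of whose members are swept out by elliptic curves. Its very general member has Picard number $1$ and is swept out by surfaces birational to K3 surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

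Let $X$ be a complex projective hyper-K\"ahler manifold of dimension $2n$, with Beauville--Bogomolov form $q$. The covering genus of $X$ is the least $g$ such that a general point of $X$ lies on a curve of geometric genus $g$. The covering gonality is defined similarly (see \cite{BDELU}). Since $X$ is not uniruled, its covering genus is at least $1$. When equality holds, we say that $X$ is \emph{swept out by elliptic curves}.

Every projective K3 surface has this property, by the theorem of Bogomolov and Mumford (see \cite{MoriMukai} and \cite[Chapter 13]{HuybrechtsK3}). Hence so do its Hilbert schemes of points. These, however, have Picard number at least $2$, so they are special in their polarized moduli spaces. In \cite[Question 1.2]{Voisin22}, Voisin asked whether a projective hyper-K\"ahler manifold which is very general in moduli can be swept out by elliptic curves. The question is related to Lang's conjecture \cite{Lang} that, on a projective variety which is not of general type, the nonconstant rational images of abelian varieties are Zariski dense.

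For very general $X$ of dimension at least $4$, the known results are lower bounds for the genus of special covering families. Voisin \cite{Voisin22} and Bai \cite{Bai} bounded from below the genus of the fibers of a rational fibration of $X$ into curves. Bottini and Huybrechts \cite[Theorem E]{BottiniHuybrechts} proved that the curves of a covering family which all pass through one point have genus at least $n$, so that they are never elliptic. To our knowledge, no hyper-K\"ahler manifold of Picard number $1$ and dimension at least $4$ was known to be swept out by elliptic curves.

We answer Voisin's question affirmatively in every dimension $2n\geq6$. Recall that $X$ is of type $\Kum^n$ if it is a deformation of the generalized Kummer variety of dimension $2n$ \cite{Beauville}. The moduli spaces of polarized manifolds of this type have dimension $4$.

\begin{theorem}\label{thmmain}
Let $n\geq 3$ and put $m:=\gcd(5,n+1)$. The moduli space of primitively polarized manifolds $(X,L)$ of type $\Kum^n$ with
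\[
q(L)=\frac{2(n+1)(8n-17)}{m^2}
\]
and $L$ of divisibility $2(n+1)/m$ has an irreducible component $\cM_n$ with the following properties.
\begin{enumerate}
\item For $(X,L)$ in a dense Zariski open subset of $\cM_n$, a general point of $X$ lies on a surface birational to a K3 surface.
\item For every $(X,L)\in\cM_n$, the manifold $X$ is swept out by elliptic curves.
\end{enumerate}
\end{theorem}

Here the divisibility of $L$ is the positive generator of $q(L,H^2(X,\bZ))$. For instance, we obtain sixfolds with $q(L)=56$ and divisibility $8$, and eightfolds with $q(L)=6$ and divisibility $2$.

The family $\cM_n$ is locally complete. Its very general member therefore has Picard number $1$, and the Mumford--Tate group of its transcendental lattice is as large as possible. All members of $\cM_n$ have covering genus $1$ and covering gonality $2$, and satisfy the conjecture of Lang recalled above.

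The theorem concerns one component in each dimension. It does not decide whether very general fourfolds, or very general members of other components, are swept out by elliptic curves. The choice of deformation type matters for part (1): its analogue fails for all manifolds of type $\mathrm{K3}^{[n]}$, $n\geq2$, or OG10 with Picard number $1$ (Proposition \ref{proprank}).

To prove Theorem \ref{thmmain}, we construct the K3 surfaces along infinitely many Noether--Lefschetz divisors, with a bound on their degree which does not depend on the divisor.

The construction is modeled on Voisin's rational map from the square of the variety of lines of a cubic fourfold to the associated hyper-K\"ahler eightfold \cite{Voisin16}, and on its description by extensions of stable objects, due to Chen \cite{Chen}. The stability of our extensions follows from a lattice point argument of Bayer and Macr\`i \cite[Section 9]{BayerMacriMMP}, which was applied to categories with numerical Grothendieck group of rank $2$ in \cite{LLPZ}. Bayer, Perry, Pertusi and Zhao have announced a description of locally complete families of Kummer type by means of noncommutative abelian surfaces (see \cite{Pertusi}). We do not use it: all our moduli spaces live on ordinary abelian surfaces.

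The proof consists of a construction on a fixed abelian surface and of an argument in moduli.

In Section \ref{secgeneral} we collect what we need about stable objects. In Section \ref{seclattice} we consider an abelian surface $A$ of Picard number $1$ and suitable large degree $2d$, with Mukai vectors $u$, $w$ satisfying
\[
u^2=4,\qquad \langle u,w\rangle=1,\qquad w^2=2n-4 .
\]
We choose a stability condition for which all stable objects of small mass have their Mukai vectors in the positive definite lattice $\bZ u\oplus\bZ w$ (Lemma \ref{lemgap}). The moduli space $M(u)$ is then $A^{[2]}\times\widehat A$, hence is fibered in Kummer surfaces (Proposition \ref{propMu}). In Section \ref{secext} we show that taking extensions defines a rational map
\[
\psi: M(u)\times M(w)\dashrightarrow M(u+w)
\]
which is defined and \'etale outside a subset of codimension at least $2$. In Section \ref{secK3} we deduce that the images of the Kummer surfaces sweep out a general Albanese fiber $K$ of $M(u+w)$, which is of type $\Kum^n$, and we bound their degree in terms of $n$ alone.

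In Section \ref{secmoduli} we let $A$ and $d$ vary. The manifolds swept out by K3 surfaces of bounded degree form a constructible subset of the moduli space (Lemma \ref{lemconstructible}). This subset contains a $3$-dimensional family of manifolds $K$ for each of infinitely many $d$, so it has dimension $4$ (Lemma \ref{lemdim}). The theorem follows.

\section{General facts about stable objects on abelian surfaces}\label{secgeneral}

Let $A$ be an abelian surface with $\NS(A)=\bZ H$, where $H$ is ample and $H^2=2d$. Let $\widehat A$ be its dual, and fix a nonzero class $\omega\in H^{2,0}(A)$.

\subsection{Stability conditions}\label{subsecstab}
The Mukai pairing on $H^{ev}(A,\bZ)$ is
\[
\langle (x,\xi,z),(x',\xi',z')\rangle:=\xi\cdot\xi'-xz'-x'z .
\]
It is even and unimodular. The Mukai vector of $E\in D^b(A)$ is $\ch(E)$. It belongs to the sublattice $N:=\bZ\oplus\bZ H\oplus\bZ$, of signature $(2,1)$, and $\chi(E,F)=-\langle\ch (E),\ch (F)\rangle$.

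For $\tau=s+it$ in the upper half plane, let $\sigma_\tau$ be Bridgeland's stability condition associated with $(sH,tH)$. Its central charge is
\begin{equation}\label{eqZ}
Z_\tau(x,yH,z)=\langle e^{\tau H},(x,yH,z)\rangle=2d\tau y-z-d\tau^2x .
\end{equation}
The real and imaginary parts of $e^{\tau H}=(1,\tau H,d\tau^2)$ are orthogonal and both have square $2dt^2$. In particular, $\Ker Z_\tau\subset N_\bR$ is a negative line. We use the following facts (see \cite[Sections 9, 14, 15]{Bridgeland} and \cite{MYY, Yoshioka16}).
\begin{enumerate}
\item The Mukai vector $a$ of a stable object satisfies $a^2\geq0$.
\item For a fixed object with primitive Mukai vector, stability is an open condition on $\tau$ and semistability is a closed condition.
\item If $s<0$, a torsion free sheaf of rank $1$ with $c_1=0$ is $\sigma_{s+it}$-semistable for $t\gg0$.
\end{enumerate}

Let $a\in N$ be primitive with $a^2>0$. We say that $\sigma_\tau$ is \emph{generic for $a$} if there is no decomposition
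\begin{equation}\label{eqdecomp}
a=a_1+a_2,\qquad a_j\in N,\quad a_j^2\geq0,\quad Z_\tau(a_j)\in\bR_{>0}\,Z_\tau(a).
\end{equation}
The plane $Z_\tau^{-1}(\bR Z_\tau(a))$ has signature $(1,1)$. Its nonzero vectors of nonnegative square form two convex cones, separated by the line $\Ker Z_\tau$. It follows that a generic $\sigma_\tau$ lies on none of the walls for $a$ of \cite[Definition 1.2]{Yoshioka16}. By (1), it also follows that all $\sigma_\tau$-semistable objects of class $a$ are then stable.

\subsection{The Mukai homomorphism}\label{subsectheta}
Let $T$ be a smooth variety and let $p$, $\pi$ be the projections of $A\times T$ to $A$ and $T$. For a perfect complex $\cE$ on $A\times T$ and $\alpha=(x,\xi,z)\in H^{ev}(A,\bC)$, put
\[
\theta_\cE(\alpha):=\big[\pi_*\big(\ch(\cE)\cdot p^*(x,-\xi,z)\big)\big]_{2}\in H^2(T,\bC),
\]
where $[\ ]_2$ is the component in $H^2$. This is compatible with base change, additive in exact triangles, and zero for constant families. If the fibers of $\cE$ have class $a$, then, for a line bundle $\cN$ on $T$ and $G\in D^b(A)$,
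\begin{align}
\theta_{\cE\otimes\pi^*\cN}(\alpha)&=\theta_\cE(\alpha)-\langle\alpha,a\rangle\, c_1(\cN),\label{eqtwist}\\
\theta_\cE(\ch (G))&=c_1\big(R\pi_*\RHom(p^*G,\cE)\big).\label{eqGRR}
\end{align}
The second equality is Grothendieck--Riemann--Roch.

\subsection{Moduli spaces}
Let $a\in N$ be primitive with $a^2>0$, and suppose that $\sigma_\tau$ is generic for $a$. Let $M(a)$ be the coarse moduli space of $\sigma_\tau$-stable objects of class $a$ and fixed phase. A quasi-universal family defines a map $\theta_a:a^\perp\otimes\bC\to H^2(M(a),\bC)$, where $a^\perp$ is taken in $H^{ev}(A,\bZ)$. If $f:T\to M(a)$ is induced by a family $\cE$, then $f^*\theta_a=\theta_\cE$ on $a^\perp\otimes\bC$. A universal family exists if $\langle a,a'\rangle=1$ for some $a'\in N$.

\begin{theorem}\label{thmmoduli}
Under these assumptions, the following hold.
\begin{enumerate}
\item The space $M(a)$ is a nonempty connected smooth projective variety of dimension $a^2+2$.
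\item If $a^2\geq6$, every fiber $K$ of the Albanese map $M(a)\to A\times\widehat A$ is a hyper-K\"ahler manifold of generalized Kummer type and dimension $a^2-2$. The map $\theta_a$ induces a Hodge isometry $a^\perp\cong H^2(K,\bZ)$.
\item The class $\theta_a(0,\omega,0)$ is represented by a holomorphic symplectic form $\omega_a$ on $M(a)$.
\item Put $\xi:=\Img\big(e^{\tau H}/Z_\tau(a)\big)\in a^\perp\otimes\bR$. One of the classes $\pm\theta_a(\xi)$ has positive degree on every curve in $M(a)$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are due to Yoshioka \cite{Yoshioka01} for sheaves and to Minamide, Yanagida and Yoshioka \cite{MYY} in general; see \cite[Theorem 1.13]{Yoshioka16}. Part (4) is the Positivity Lemma of Bayer and Macr\`i \cite{BayerMacriProj}. The form in (3) is Mukai's \cite{Mukai}, up to a nonzero constant (see \cite[Chapter 10]{HuybrechtsLehn}). Indeed, $\ch_2$ of a family is half the trace of the square of its Atiyah class, and the component of the Atiyah class along the base is the Kodaira--Spencer map. Hence $\omega_a$ is, at the point $E$, a nonzero multiple of the Serre duality pairing on the tangent space $\Ext^1(E,E)$.

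We will pass from cohomology classes to forms as follows.

\begin{lemma}\label{lemforms}
Let $f$ be a morphism from a smooth variety $T$ to a smooth projective variety $M$ and let $\eta\in H^0(M,\Omega^2_M)$. If the class of $f^*\eta$ in $H^2(T,\bC)$ is zero, then $f^*\eta=0$.
\end{lemma}
\begin{proof}
We may assume that $T$ is affine. Choose a smooth projective compactification $\overline T$ to which $f$ extends. The kernel of $H^2(\overline T,\bC)\to H^2(T,\bC)$ is spanned by divisor classes, so it meets $H^{2,0}(\overline T)$ trivially.
\end{proof}

\section{A stability condition associated to a positive definite lattice}\label{seclattice}

\subsection{The lattice}\label{subseclattice}
Fix $n\geq3$. For an integer $r$, put
\[
b:=n-2,\qquad D:=8b-1,\qquad d:=b+r(2r-1),\qquad c:=4r-1,
\]
so that $c^2=8d-D$.

\medskip
\noindent{\bf Hypothesis:} Until the end of Section \ref{secK3}, the integer $r$ is so large that
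\begin{equation}\label{eqhyp}
r>2b\qquad\text{and}\qquad 2d>(2n+2)D,
\end{equation}
and $A$ is an abelian surface with $\NS(A)=\bZ H$, $H$ ample and $H^2=2d$.
\medskip

Consider the Mukai vectors
\[
u:=(1,0,-2),\qquad w:=(r,-H,2r-1),\qquad v:=u+w .
\]
They satisfy
\begin{equation}\label{eqgram}
u^2=4,\quad\langle u,w\rangle=1,\quad w^2=2b,\quad v^2=2b+6=2n+2,\quad (u-w)^2=2b+2 .
\end{equation}
The lattice $\Lambda:=\bZ u\oplus\bZ w$ is positive definite of discriminant $D$. It is the kernel of the linear form
\[
k:N\lra\bZ,\qquad k(x,yH,z):=2x+cy+z .
\]
Indeed, $k(u)=k(w)=0$, and the coordinates $(x,y)$ of $u$ and $w$ form a basis of $\bZ^2$. In particular, $\Lambda$ is primitive in $H^{ev}(A,\bZ)$.

We have $\langle u,v\rangle=5$, $\langle w,v\rangle=2b+1$ and $\gcd(5,2b+1)=\gcd(5,n+1)=m$. Hence $\Lambda\cap v^\perp$ is generated by
\[
\ell:=\frac{(2b+1)u-5w}{m}=\frac{(2n+2)u-5v}{m}.
\]
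From \eqref{eqgram} we obtain $\langle\ell,w\rangle=-D/m$ and
\begin{equation}\label{eqell}
\ell^2=\frac{(2n+2)D}{m^2},\qquad \ell+\langle\ell,w\rangle w=\frac{2b+1}{m}\,(u-4w).
\end{equation}
Since $u,v$ is a basis of a primitive sublattice of a unimodular lattice, $\langle u,v^\perp\rangle=\bZ$. So $\ell$ has divisibility $(2n+2)/m$ in $v^\perp$.

\subsection{The stability condition}
Put
\[
\tau_0=s_0+it_0:=\frac{-c+i\sqrt D}{2d},\qquad\sigma:=\sigma_{\tau_0},\qquad Z:=Z_{\tau_0}.
\]
Then $d\tau_0^2+c\tau_0+2=0$ and $d|\tau_0|^2=2$. The first equation says that $k(e^{\tau_0H})=0$, i.e.,
\begin{equation}\label{eqOmega}
e^{\tau_0H}\in\Lambda\otimes\bC .
\end{equation}
It also gives
\[
Z(u)=4+c\tau_0,\qquad Z(w)=1+(r-2b)\tau_0,\qquad \Img\big(\overline{Z(w)}Z(u)\big)=Dt_0>0 .
\]
By \eqref{eqhyp}, both $Z(u)$ and $Z(w)$ lie in the upper half plane. Their phases therefore satisfy
\begin{equation}\label{eqphases}
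0<\phi_w<\phi_u<1 .
\end{equation}
From now on, stability and moduli spaces refer to $\sigma$ unless otherwise stated. Objects of class $u$, resp.\ $w$, are taken with phase $\phi_u$, resp.\ $\phi_w$.

\begin{lemma}\label{lemgap}
If $a\in N$ satisfies $a^2\geq0$ and $|Z(a)|<1$, then $a\in\Lambda$. Furthermore, $|Z(a)|<1$ for $a=u$, $w$, $v$ and $u-w$.
\end{lemma}
\begin{proof}
By \eqref{eqOmega}, the real and imaginary parts of $e^{\tau_0H}$ form an orthogonal basis of $\Lambda_\bR$, each of square $2dt_0^2=D/2d$. Hence $\Lambda_\bR$ is contained in the radical of the quadratic form $|Z(a)|^2-\frac{D}{2d}a^2$ on $N_\bR$. This form is thus a multiple of $k^2$. Evaluating at $(0,0,1)$, we find
\[
|Z(a)|^2=\frac{D}{2d}\,a^2+k(a)^2 .
\]
The first assertion follows because $k(a)$ is an integer. The second follows from \eqref{eqhyp}, because the four vectors lie in $\Lambda$ and have square at most $2n+2$.
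\end{proof}

\begin{corollary}\label{corgeneric}
The stability condition $\sigma$ is generic for $u$, $w$, $v$ and $u-w$.
\end{corollary}
\begin{proof}
Let $a$ be one of these primitive vectors. In a decomposition \eqref{eqdecomp} we have $|Z(a_1)|<|Z(a)|<1$, so $a_1\in\Lambda$. Since $Z$ is injective on $\Lambda_\bR$, we obtain $a_1=\lambda a$ with $0<\lambda<1$. This is impossible.
\end{proof}

\subsection{The stable objects of class $u$}

\begin{proposition}\label{propMu}
For every subscheme $W\subset A$ of length $2$ and every $P\in\widehat A$, the sheaf $I_W\otimes P$ is $\sigma$-stable. These sheaves define an isomorphism $A^{[2]}\times\widehat A\cong M(u)$.
\end{proposition}
\begin{proof}
We claim that $\sigma_\tau$ is generic for $u$ whenever $\tau=s_0+it$ with $t\geq t_0$. Suppose that $u=a_1+a_2$ is a decomposition as in \eqref{eqdecomp}. The vectors $a_1$, $a_2$, $u$ lie in the same half of the closed positive cone of a plane of signature $(1,1)$. So the integers $\langle a_j,u\rangle$ are positive. Their sum is $4$, and we may assume that $h:=\langle a_1,u\rangle\in\{1,2\}$. As $u$ is primitive, $a_1$ is not proportional to $u$. Therefore $4a_1^2<h^2\leq4$, and $a_1^2=0$.

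Write $a_1=(x,yH,z)$. Then $dy^2=xz$ and $2x-z=h$, so
\[
(2x+z)^2=h^2+8dy^2 .
\]
By \eqref{eqZ}, the equation $\Img\big(Z_\tau(a_1)\overline{Z_\tau(u)}\big)=0$ reads
\[
y\,(2+d|\tau|^2)=s_0\,(2x+z).
\]
The right hand side is nonzero, so $y\neq0$. Squaring, and using $s_0^2=(8d-D)/4d^2$ and $D\geq7$, we obtain
\[
(2+d|\tau|^2)^2=s_0^2\Big(8d+\frac{h^2}{y^2}\Big)\leq\frac{(8d-D)(8d+4)}{4d^2}<16 .
\]
This contradicts $d|\tau|^2\geq d|\tau_0|^2=2$ and proves the claim.

By the claim and Section \ref{subsecstab}, the set of $t\geq t_0$ for which $I_W\otimes P$ is $\sigma_{s_0+it}$-stable is open, closed and nonempty. So it contains $t_0$. We obtain an injective morphism $A^{[2]}\times\widehat A\to M(u)$ between connected smooth projective sixfolds, which must be an isomorphism.
\end{proof}

\section{Extensions of stable objects}\label{secext}

The aim of this section is to construct the map $\psi$ and to show that it is defined in codimension $1$. The latter fact is what will allow us to compute degrees in Section \ref{secK3}.

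\subsection{Stability of extensions and cones}

\begin{lemma}\label{lemstable}
Let $I\in M(u)$ and $G\in M(w)$.
\begin{enumerate}
\item If $G\to F\to I$ is a nonsplit extension, then $F$ is stable of class $v$.
\item The cone of a nonzero morphism $G\to I$ is stable of class $u-w$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases the object $E$ under consideration sits in a nonsplit exact triangle $E_1\to E\to E_2$, where $(E_1,E_2)$ is $(G,I)$ in case (1) and $(I,G[1])$ in case (2). The $E_j$ are stable, and their phases satisfy $\phi_1<\phi_2<\phi_1+1$ by \eqref{eqphases}. Their classes $a_1$, $a_2$ form a basis of $\Lambda$.

Consider the Jordan--H\"older factors of the Harder--Narasimhan factors of $E$. Their phases belong to $[\phi_1,\phi_2]$, and their central charges add up to $Z(a_1+a_2)$. These central charges therefore lie in the parallelogram with vertices $0$, $Z(a_1)$, $Z(a_2)$, $Z(a_1+a_2)$. By Lemma \ref{lemgap}, the parallelogram is contained in the open unit disk and the classes of the factors lie in $\Lambda$. Since $a_1,a_2$ is a basis of $\Lambda$, each of these classes is $a_1$, $a_2$ or $a_1+a_2$.

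If $E$ is not stable, it thus has exactly two factors, and its Harder--Narasimhan filtration is a triangle $E_2'\to E\to E_1'$ with $E_j'$ stable of phase $\phi_j$. As $\Hom(E_2',E_1)=0$, the composition $E_2'\to E\to E_2$ is nonzero. Being a morphism between stable objects of the same phase, it is an isomorphism. This splits the original triangle, a contradiction.
\end{proof}

\subsection{The jumping locus}
Since $\langle u,w\rangle=1$, both $M(u)$ and $M(w)$ carry universal families. On $M(u)=A^{[2]}\times\widehat A$ we use the tensor product of the universal ideal sheaf with the Poincar\'e bundle. Denote by $\cI$ and $\cG$ the pull-backs of the two families to $A\times M(u)\times M(w)$. We also write $\omega_u$ and $\omega_w$ for the pull-backs of the symplectic forms to $M(u)\times M(w)$. By \eqref{eqgram},
\begin{equation}\label{eqdim}
\dim M(u)\times M(w)=\dim M(v)=2b+8,\qquad\dim M(u-w)=2b+4 .
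\end{equation}

\begin{proposition}\label{propcodim}
The closed subset
\[
Y:=\{(I,G):\Hom(G,I)\neq0\}\subset M(u)\times M(w)
\]
has codimension at least $2$.
\end{proposition}
\begin{proof}
Consider an irreducible component of $Y$, of codimension $e\geq0$. Choose a smooth affine dense open subset $T$ of it, over which the relative Ext sheaves of $\cG$ and $\cI$ are free and commute with base change. There is then a morphism $\cG\to\cI$ on $A\times T$ which is nonzero on every fiber. By Lemma \ref{lemstable}, its cone defines a morphism $f:T\to M(u-w)$. The additivity of $\theta$ and Lemma \ref{lemforms} give an equality of $2$-forms
\[
(\omega_u-\omega_w)|_T=f^*\omega_{u-w}.
\]
The form $\omega_u-\omega_w$ is symplectic on $M(u)\times M(w)$. By \eqref{eqdim}, the left hand side therefore has rank at least $2b+8-2e$, while the right hand side has rank at most $2b+4$. Hence $e\geq2$.
\end{proof}

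\subsection{The map $\psi$}
Let $U$ be the complement of $Y$ and let $(I,G)\in U$. Both objects lie in the heart of $\sigma$, so by Serre duality $\Ext^j(I,G)=0$ for $j\notin\{0,1,2\}$. We have $\Hom(I,G)=0$ by \eqref{eqphases}, and $\Ext^2(I,G)=\Hom(G,I)^*=0$. Thus
\[
\dim\Ext^1(I,G)=\langle u,w\rangle=1 .
\]
It follows that there is a line bundle $\cN$ on $U$ such that
\begin{equation}\label{eqN}
R\pi_*\RHom(\cI,\cG)\cong\cN^{-1}[-1],\qquad R\pi_*\RHom(\cG,\cI)\cong\cN[-1].
\end{equation}
The second isomorphism follows from the first by relative Serre duality. The element $1\in H^0(U,\cO_U)=\Ext^1(\cI,\cG\otimes\pi^*\cN)$ defines an exact triangle
\begin{equation}\label{equniv}
\cG\otimes\pi^*\cN\lra\cF\lra\cI
\end{equation}
on $A\times U$ which is nonsplit on every fiber. By Lemma \ref{lemstable}, the family $\cF$ defines a morphism
\[
\psi:U\lra M(v).
\]

\begin{proposition}\label{propetale}
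We have $\psi^*\omega_v=\omega_u+\omega_w$. In particular, $\psi$ is \'etale.
\end{proposition}
\begin{proof}
The class $(0,\omega,0)$ is orthogonal to $w$. So the equality holds in $H^2(U,\bC)$ by \eqref{equniv} and \eqref{eqtwist}, and it holds for forms by Lemma \ref{lemforms}. As $\omega_u+\omega_w$ is nondegenerate, the differential of $\psi$ is everywhere injective. We conclude by \eqref{eqdim}.
\end{proof}

\section{The K3 surfaces in the Albanese fibers}\label{secK3}

\subsection{The polarization}
We write $T(X)$ for the transcendental lattice of a surface or of a hyper-K\"ahler manifold $X$.

\begin{lemma}\label{lemample}
Let $K$ be a fiber of the Albanese map of $M(v)$. Then $K$ is of type $\Kum^n$, and $T(K)$ is Hodge isometric to $T(A)$. One of the classes $\pm\theta_v(\ell)|_K$ is a primitive polarization $L$, with the square and divisibility given in Theorem \ref{thmmain}.
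\end{lemma}
\begin{proof}
Everything except ampleness follows from Theorem \ref{thmmoduli} (2) and Section \ref{subseclattice}, since $D=8n-17$. By \eqref{eqOmega}, the nonzero vector $\Img(e^{\tau_0H}/Z(v))$ lies in $\Lambda_\bR$. It is orthogonal to $v$, hence proportional to $\ell$. By Theorem \ref{thmmoduli} (4), we can choose the sign so that $L$ has positive degree on every curve in $K$. Since $q(L)>0$, the Fujiki relation shows that $L$ is big. By the base point free theorem $L$ is semiample, and therefore ample.
\end{proof}

\subsection{The Kummer surfaces}
Proposition \ref{propMu} and the sum map $A^{[2]}\to A$ give a smooth projective morphism
\[
\mu:M(u)\times M(w)\lra A\times\widehat A\times M(w).
\]
Let $S$ be a fiber of $\mu$. After a translation of $A$, it is identified with the Kummer surface of $A$. Let $\epsilon:\widetilde A\to A$ be the blow-up of the sixteen $2$-torsion points and let $\kappa:\widetilde A\to S$ be the quotient by $-1$. Its branch divisor consists of sixteen disjoint $(-2)$-curves. It has class $2\delta$, where $\delta:=-c_1(\kappa_*\cO_{\widetilde A})$.

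\begin{lemma}\label{lemkummer}
The restriction of $\omega_u$ to $S$ is nonzero, and $\big(\theta_\cI(u-4w)|_S\big)^2=8D$.
\end{lemma}
\begin{proof}
Up to a twist by a fixed element of $\widehat A$, the restriction of $\cI$ to $A\times S$ is the ideal sheaf of $\widetilde A$, embedded by $(\epsilon,\kappa)$. It has $c_1=0$ and $\ch_2=-[\widetilde A]$, and its derived direct image on $S$ has first Chern class $\delta$. Therefore
\[
\theta_\cI(x,\xi,z)|_S=\kappa_*\epsilon^*\xi+x\delta .
\]
We have $\kappa^*\kappa_*\epsilon^*\xi=2\epsilon^*\xi$. This proves the first assertion. It also shows that $\kappa_*\epsilon^*H$ has square $4d$ and is orthogonal to $\delta$. Since $\delta^2=-8$ and $u-4w=(-c,4H,-2c)$, the required square is $64d-8c^2=8D$.
\end{proof}

\subsection{The bound on the degree}
Put
\[
C_n:=\frac{8D(2b+1)^2}{m^2}=\frac{8(8n-17)(2n-3)^2}{m^2}.
\]
Note that $C_n$ does not depend on $r$ or on $A$.

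\begin{proposition}\label{propcover}
Let $K$ be a general fiber of the Albanese map of $M(v)$. A general point of $K$ lies on a surface $\Sigma\subset K$ which is birational to a K3 surface and satisfies $L^2\cdot\Sigma\leq C_n$.
\end{proposition}
\begin{proof}
By Proposition \ref{propcodim}, the fibers of $\mu$ over a dense open subset $V$ meet $Y$ in finite sets. By Proposition \ref{propetale}, the set $\psi(\mu^{-1}(V)\setminus Y)$ is open in $M(v)$. Let $K$ be an Albanese fiber which meets this open set. A general point of $K$ then lies on $\psi(S^\circ)$, where $S$ is a fiber of $\mu$ over $V$ and $S^\circ:=S\setminus Y$.

Let $\Sigma$ be the closure of $\psi(S^\circ)$. It is a surface because $\psi$ is \'etale. It is contained in $K$ because rational maps from $S$ to abelian varieties are constant. A resolution of $\Sigma$ is dominated by $S$, so it has irregularity $0$ and $P_2\leq1$. It carries a nonzero holomorphic $2$-form, since $\psi^*\omega_v$ restricts to $\omega_u\neq0$ on $S^\circ$. Thus it is regular with $p_g=P_2=1$, and so it is birational to a K3 surface.

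It remains to bound the degree. The family $\cG$ is constant on $S$. By \eqref{eqGRR} and \eqref{eqN}, we have $c_1(\cN)=-\theta_\cI(w)$ on $S^\circ$. Using \eqref{equniv}, \eqref{eqtwist} and \eqref{eqell}, we obtain, in $H^2(S^\circ,\bC)=H^2(S,\bC)$,
\[
\psi^*\theta_v(\ell)=\theta_\cI(\ell)-\langle\ell,w\rangle c_1(\cN)=\theta_\cI\big(\ell+\langle\ell,w\rangle w\big)=\frac{2b+1}{m}\,\theta_\cI(u-4w).
\]
By Lemma \ref{lemkummer}, this class has square $C_n$.

Let $\beta:\widetilde S\to S$ be a sequence of blow-ups over $S\cap Y$ such that $\psi|_{S^\circ}$ extends to a morphism $g:\widetilde S\to K$. Up to sign, the class above is $\beta_*g^*L$. The intersection form is negative definite on the span of the exceptional curves of $\beta$. Hence
\[
L^2\cdot\Sigma\leq(g^*L)^2\leq(\beta_*g^*L)^2=C_n .\qedhere
\]
\end{proof}

\section{The general member of the moduli space}\label{secmoduli}

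\subsection{Manifolds swept out by K3 surfaces}
We say that a polarized manifold $(X,L)$ is \emph{swept out by K3 surfaces of degree at most $C$} if a general point of $X$ lies on a surface $\Sigma$ which is birational to a K3 surface and satisfies $L^2\cdot\Sigma\leq C$.

\begin{lemma}\label{lemconstructible}
Let $\cX\to B$ be a smooth projective family of polarized manifolds over a complex scheme of finite type. The points of $B$ whose fiber is swept out by K3 surfaces of degree at most $C$ form a constructible set.
\end{lemma}
\begin{proof}
The integral surfaces of degree at most $C$ in the fibers form a bounded family. So they are the fibers of a flat family over a $B$-scheme $T$ of finite type. By resolution of singularities, generic smoothness and Noetherian induction, $T$ is a finite union of smooth locally closed subvarieties over which this family has a simultaneous resolution. By semicontinuity, we may also assume that the irregularity, $p_g$ and $P_2$ of the resolutions are constant on each stratum.

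The surfaces birational to K3 surfaces are those with irregularity $0$ and $p_g=P_2=1$. They are thus parametrized by a union of strata, and their union in $\cX$ is constructible. The set of points of $B$ over which a constructible subset of $\cX$ is dense in the fiber is again constructible.
\end{proof}

The next statement is not needed for Theorem \ref{thmmain}. It explains why we work with manifolds of Kummer type.

\begin{proposition}\label{proprank}
Suppose that a polarized hyper-K\"ahler manifold $X$ is swept out by K3 surfaces of bounded degree. Then $T(X)_\bQ\cong T(S)_\bQ$ as Hodge structures, for a general member $S$ of a covering family. In particular, $T(X)$ has rank at most $21$.
\end{proposition}
\begin{proof}
By the previous proof, there are a smooth projective family $\cS\to T$ of surfaces birational to K3 surfaces, with $T$ smooth and irreducible, and a dominant morphism $g:\cS\to X$ which is generically injective on the fibers. Let $\eta$ be the symplectic form of $X$.

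Suppose that $g^*\eta$ vanishes on the fibers $S_t$. It then induces a section of $\Omega^1_{S_t}\otimes\Omega^1_{T,t}$, which is zero because $S_t$ is regular. So the vectors tangent to the fibers lie in the kernel of $g^*\eta$. At a general point of $\cS$ this kernel is $\Ker dg$, and we obtain a contradiction.

Hence, for general $t$, the map $g^*:T(X)_\bQ\to T(S_t)_\bQ$ is a nonzero morphism of simple Hodge structures. It is therefore an isomorphism.
\end{proof}

For Picard number $1$, the rank of $T(X)$ is $22$ in type $\mathrm{K3}^{[n]}$ with $n\geq2$, and $23$ in type OG10. In type $\Kum^n$ it is $6$, so the K3 surfaces which sweep out a very general member of $\cM_n$ have Picard number $16$.

\subsection{Varying the abelian surface}
Let $\cM$ be the moduli space of primitively polarized manifolds of type $\Kum^n$ with the square and divisibility of Theorem \ref{thmmain}. It is quasi-projective, of pure dimension $4$. It is the geometric quotient, by a projective linear group, of a smooth quasi-projective subscheme $\cH$ of a Hilbert scheme (see \cite{Viehweg, GHS}). The irreducible components of $\cM$ are the images of those of $\cH$.

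Let $\cM'\subset\cM$ be the set of pairs $(X,L)$ which are swept out by K3 surfaces of degree at most $C_n$. It is constructible, by Lemma \ref{lemconstructible} applied to the universal family over $\cH$.

\begin{lemma}\label{lemdim}
The set $\cM'$ has dimension $4$.
\end{lemma}
\begin{proof}
Suppose that $\dim\cM'\leq3$. Taking multisections of $\cH\to\cM$ and using Noetherian induction, we find finitely many smooth irreducible varieties $B_j\subset\cH$, of dimension at most $3$, whose images cover $\cM'$. Let $T_j$ be the transcendental lattice of a very general fiber over $B_j$. Choose $r$ satisfying \eqref{eqhyp} and such that $2d>|\operatorname{disc}T_j|$ for all $j$.

Let $\Gamma$ be the primitive second cohomology lattice of an abelian surface with a polarization of type $(1,d)$. It has signature $(2,3)$ and discriminant $\pm2d$. The periods of those surfaces $A$ which have Picard number $1$ form a subset of positive measure of the $3$-dimensional period domain of $\Gamma$. By Lemma \ref{lemample} and Proposition \ref{propcover}, for each such $A$, the Hodge structure $T(A)$ is isometric to the transcendental lattice of a fiber over some $B_j$.

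Over the universal cover $\widetilde B_j$, identify the second cohomology groups of the fibers with a fixed lattice. For each primitive embedding $\iota$ of $\Gamma$ in this lattice, let $\widetilde B_{j,\iota}\subset\widetilde B_j$ be the closed analytic subset where $H^{2,0}\subset\iota(\Gamma)\otimes\bC$. We keep only those $\iota$ for which $\iota(\Gamma)$ is the transcendental lattice of some fiber. Then $\widetilde B_{j,\iota}\neq\widetilde B_j$, since otherwise $\iota(\Gamma)$ would be the transcendental lattice of a very general fiber, contrary to our choice of $d$.

The periods of all the surfaces $A$ above thus lie in the images, under holomorphic maps, of countably many analytic spaces $\widetilde B_{j,\iota}$ of dimension at most $2$. These images have measure zero, a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{thmmain}}
By Lemma \ref{lemdim}, the constructible set $\cM'$ contains a dense open subset of an irreducible component $\cM_n$ of $\cM$. This proves (1).

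To prove (2), let $B$ be the component of $\cH$ above $\cM_n$ and let $\cX\to B$ be the universal family, with fibers $X_y$. For $e\geq1$, the stack of one-pointed stable maps of genus $1$ and degree $e$ to the fibers is proper over $B$. So the image $W_e\subset\cX$ of its evaluation map is closed. Since $\cX\to B$ is an open map, the set
\[
B_e:=\{y\in B: X_y\subset W_e\}
\]
is closed as well.

Every projective K3 surface is dominated by a one-parameter family of elliptic curves (\cite{MoriMukai}, \cite[Chapter 13]{HuybrechtsK3}). Hence any surface in a fiber $X_y$ which is birational to a K3 surface is contained in some $W_e$. If $y$ maps to $\cM'$, the countable union of the closed sets $W_e$ therefore contains a dense open subset of $X_y$, and one of them must contain $X_y$. So the countable union of the closed sets $B_e$ contains a dense open subset of $B$. It follows that $B=B_e$ for some $e$.

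Thus, for every $(X,L)\in\cM_n$, every point of $X$ lies on an integral curve of degree at most $e$ and geometric genus at most $1$. As $X$ is not uniruled, its rational curves of degree at most $e$ lie in a proper closed subset. A general point of $X$ therefore lies on a curve of geometric genus $1$.
\qed

\end{document}
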